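\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jy}{\langle y\rangle}

\begin{document}
\title[Finite time rupture of thin films]{On finite time rupture of van der Waals force driven thin films in the physical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the van der Waals thin film equation
\[
h_t=\nabla\cdot\Big(h^3\nabla\Big(\frac13h^{-3}-\Delta h\Big)\Big)
\]
on a two dimensional substrate. We prove that it has infinitely many smooth radial self-similar solutions which rupture at one point in finite time, with the law $\min h\sim(T-t)^{1/5}$ predicted by Zhang and Lister. In any bounded smooth domain with Neumann boundary conditions, these singularities occur at any prescribed finite set of points and with any prescribed volume. The corresponding initial data are dense among nonnegative $H^1$ functions. We also show that finite time rupture occurs for an open set of data, namely whenever the energy is below $32/27$ times the (negative) energy of the flat film of the same volume.
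\end{abstract}
\maketitle

\section{Introduction}

A viscous film of thickness $h$ on a solid surface, moving under surface tension and an attractive van der Waals force, is described in the lubrication approximation \cite{WD} by
\begin{equation}\label{tfe}
h_t=\nabla\cdot(h^3\nabla p),\qquad p=\frac13h^{-3}-\Delta h .
\end{equation}
We take the substrate to be either $\R^2$ or a bounded smooth domain $\Omega\subset\R^2$. In the second case we impose
\begin{equation}\label{bc}
\frac{\partial h}{\partial\nu}=\frac{\partial p}{\partial\nu}=0\quad\text{on }\partial\Omega,
\end{equation}
or equivalently $\partial_\nu h=\partial_\nu\Delta h=0$. For positive solutions the average thickness $\bar h=|\Omega|^{-1}\int_\Omega h$ is then conserved, and the energy
\[
E(h)=\int_\Omega\Big(\frac12|\nabla h|^2-\frac16h^{-2}\Big)
\]
satisfies
\begin{equation}\label{energy}
\frac{d}{dt}E(h)=-D,\qquad D=\int_\Omega h^3|\nabla p|^2 .
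\end{equation}

The model is meant to explain how a film develops dry spots. Zhang and Lister \cite{ZL} found numerically that $h$ vanishes at a finite time $T$ in a self-similar way,
\begin{equation}\label{ss}
h(x,t)=(T-t)^{1/5}H\Big(\frac{|x|}{(T-t)^{2/5}}\Big),
\end{equation}
where $H(r)$ grows like $r^{1/2}$. Witelski and Bernoff \cite{WB1,WB2} computed discrete families of such solutions and found that rupture generically takes place at isolated points. Formal asymptotics and further computations can be found in \cite{CTW,Dal}. As far as we know, the existence of a smooth solution of the form \eqref{ss} has not been proved; see \cite[Section 1.3]{HJ} for a recent survey.

The closest rigorous results are either one dimensional or stationary. In one dimension, Chou and Kwong \cite{CK} proved finite time rupture of periodic solutions under an energy criterion, and Hilder and Jansen \cite{HJ} proved it for $h_t+(h^nh_{xxx})_x=0$ with $0<n<1$. For steady states, Jiang and Ni \cite{JN} classified the radial solutions. They showed that for each positive pressure exactly one of these has a rupture, and that near the origin it behaves like
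\[
c_*|x|^{1/2},\qquad c_*=(4/3)^{1/4}.
\]
Rupture sets of nonradial steady states were studied in \cite{DWW}. These results do not tell us whether a positive film on a two dimensional substrate can rupture in finite time. We will show that it can, and that it can do so according to \eqref{ss}.

Let $\mathcal O$ be the set of $h_0\in H^2(\Omega)$ with $\partial_\nu h_0=0$ and $\min_{\overline\Omega}h_0>0$. Each $h_0\in\mathcal O$ generates a maximal positive solution of \eqref{tfe}, \eqref{bc} on an interval $[0,T)$; see Section \ref{sec:prelim}. Our first theorem is a two dimensional counterpart of the result of Chou and Kwong.

\begin{theorem}\label{thm:energy}
Let $h_0\in\mathcal O$ have average $\bar h$, and suppose that
\begin{equation}\label{crit}
E(h_0)<\frac{32}{27}E(\bar h)=-\frac{16}{81}\,\frac{|\Omega|}{\bar h^{2}} .
\end{equation}
Then $T<\infty$ and $\liminf_{t\to T}\min_{\overline\Omega}h(\cdot,t)=0$.
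\end{theorem}

Condition \eqref{crit} is open in $\mathcal O$, and it can be met for every $\Omega$ and $\bar h$. Indeed, if $0\le\varphi\in C_c^\infty(\Omega)$ has average $1$, then $E(\delta+(\bar h-\delta)\varphi)\to-\infty$ as $\delta\to0^+$.

We turn to the form of the singularity. The function \eqref{ss} solves \eqref{tfe} exactly when
\begin{equation}\label{profile}
H''+\frac1rH'=\frac13H^{-3}-P,\qquad (rH^3P')'=\frac r5\,(2rH'-H).
\end{equation}
We call a solution $H$ of \eqref{profile} a \textit{rupture profile} if $H(|y|)$ is smooth and positive on $\R^2$ and, for some $A>0$, the function $H-Ar^{1/2}$ and all its derivatives decay faster than any power of $r$ as $r\to\infty$. The solution \eqref{ss} then extends smoothly to $t=T$ away from the origin, with $h(x,T)=A|x|^{1/2}$. The following is our main theorem.

\begin{theorem}\label{thm:profile}
There are infinitely many rupture profiles. More precisely, there is a sequence of rupture profiles $H_k$, with constants $A_k$, such that $H_k\to c_*r^{1/2}$ locally uniformly on $[0,\infty)$ and
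\[
\lim_{k\to\infty}A_k=c_*,\qquad
\lim_{k\to\infty}\frac{H_{k+1}(0)}{H_k(0)}=e^{-\pi/\sqrt3}.
\]
\end{theorem}

Thus the steady singularity of Jiang and Ni is a limit of singularities which form dynamically from smooth films.

The solutions \eqref{ss} have infinite volume. Our last theorem places them in an arbitrary container holding an arbitrary amount of fluid.

\begin{theorem}\label{thm:domain}
Let $a_1,\dots,a_l\in\Omega$ be distinct points and let $H^{(1)},\dots,H^{(l)}$ be rupture profiles. Let $0\le h_*\in H^1(\Omega)$, $h_*\not\equiv0$, and $\varepsilon>0$. Then there exist $T\in(0,\varepsilon)$ and a solution $h$ of \eqref{tfe}, \eqref{bc}, smooth and positive on $\overline\Omega\times[0,T]$ except at the points $(a_i,T)$, such that
\[
\int_\Omega h(\cdot,0)=\int_\Omega h_*,\qquad\|h(\cdot,0)-h_*\|_{H^1}<\varepsilon,
\]
and, near each $(a_i,T)$,
\[
h(x,t)=(T-t)^{1/5}H^{(i)}\Big(\frac{|x-a_i|}{(T-t)^{2/5}}\Big)+O\big(|x-a_i|+(T-t)^{2/5}\big).
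\]
\end{theorem}

In particular $(T-t)^{-1/5}\min h(\cdot,t)$ has a positive limit. Taking $h_*$ constant, we see that every flat film, including a linearly stable one, can be made to rupture by an arbitrarily small $H^1$ perturbation which preserves the volume.

\begin{remark}
Along the numerical family of \cite{WB2,Dal}, the constant $A$ appears to tend to $0$, so the sequence in Theorem \ref{thm:profile} is a different one. We do not construct the particular profile which is numerically stable, and we make no claim about the stability of $H_k$. Nor do we show that the ruptures in Theorem \ref{thm:energy} are self-similar.
\end{remark}

Theorem \ref{thm:profile} is proved by matching a concentrated smooth steady state to a perturbation of the singular one. This strategy comes from the supercritical heat equation; see Troy \cite{Tr}, Budd and Qi \cite{BQ}, and Collot, Rapha\"el and Szeftel \cite{CRS}. Our equation is quasilinear and of fourth order, and two growing modes must be removed at infinity. We use the pressure at the origin as a second parameter, and obtain the required nondegeneracy from the Phragm\'en--Lindel\"of principle. Theorem \ref{thm:domain} is in the spirit of Merle's construction of blow-up at prescribed points \cite{Me}. Its proof is a parabolic version of the weighted space method for isolated singularities \cite{CHS,MP}.

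Section \ref{sec:prelim} shows that a solution can cease to exist only by rupturing. Theorems \ref{thm:energy}, \ref{thm:profile} and \ref{thm:domain} are proved in Sections \ref{sec:energy}, \ref{sec:profile} and \ref{sec:domain} respectively.

\section{Preliminaries}\label{sec:prelim}

In this section and the next, $\|\cdot\|_q$ is the norm of $L^q(\Omega)$. Let
\[
E_0=L^2(\Omega),\qquad E_1=\{h\in H^4(\Omega):\partial_\nu h=\partial_\nu\Delta h=0\}.
\]

\begin{proposition}\label{prop:local}
For each $h_0\in\mathcal O$, problem \eqref{tfe}, \eqref{bc} has a maximal solution
\[
h\in C([0,T);\mathcal O)\cap C((0,T);E_1)\cap C^1((0,T);E_0),
\]
unique among such solutions which are locally H\"older continuous from $[0,T)$ to $E_0$. If $T<\infty$, then $\sup_{t<T}\|h\|_{H^2}=\infty$ or $\inf_{\Omega\times[0,T)}h=0$.
\end{proposition}

\begin{proof}
This is Amann's theorem on quasilinear parabolic equations \cite[Section 12]{Am}, in the form \cite[Theorem 1.1]{MW}. We check its hypotheses. The complex interpolation spaces satisfy $E_{1/2}=\{h\in H^2:\partial_\nu h=0\}$ and $E_{3/8}\subset H^{3/2}\subset W^{1,4}$. The equation reads $h_t+\mathcal A(h)h=0$, where
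\[
\mathcal A(v)h=\nabla\cdot(v^3\nabla\Delta h+v^{-1}\nabla h).
\]
The map $v\mapsto\mathcal A(v)\in\mathcal L(E_1,E_0)$ is locally Lipschitz on the open set of strictly positive functions in $E_{3/8}$. Moreover, $\mathcal A(v)$ is a relatively compact perturbation of $v^3\Delta^2$, which is self-adjoint and nonnegative in $L^2(v^{-3}dx)$ with domain $E_1$. Hence $-\mathcal A(v)$ generates an analytic semigroup.
\end{proof}

In two dimensions an $H^1$ bound does not control the mobility $h^3$. Nevertheless, only the second alternative matters. Related estimates for the Cahn--Hilliard equation with bounded mobility appear in \cite{CGGG}.

\begin{lemma}\label{lem:cont}
If $T<\infty$, then $\liminf_{t\to T}\min_{\overline\Omega}h(\cdot,t)=0$.
\end{lemma}

\begin{proof}
Otherwise $h\ge\delta>0$ on $\overline\Omega\times[0,T)$. By \eqref{energy} and conservation of volume, $\|h\|_{H^1}\le C$ and $\int_0^TD\,dt<\infty$. Since $\nabla\Delta h=-\nabla p-h^{-4}\nabla h$, elliptic regularity gives
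\begin{equation}\label{H3}
\int_0^T\|h\|_{H^3}^2\,dt<\infty .
\end{equation}
Let $y=e+\|\Delta h\|_2^2$. We multiply
\[
h_t=-h^3\Delta^2h-3h^2\nabla h\cdot\nabla\Delta h-\Delta\log h
\]
by $2\Delta^2h$ and integrate. Young's inequality yields
\[
y'+\delta^3\|\Delta^2h\|_2^2\le C\|h\|_\infty\|\nabla h\|_4^2\|\nabla\Delta h\|_4^2+C\big(y+\|\nabla h\|_4^4\big).
\]
By Ladyzhenskaya's inequality and elliptic regularity,
\[
\|\nabla h\|_4^2\le Cy^{1/2},\qquad\|\nabla\Delta h\|_4^2\le C\|h\|_{H^3}\big(1+\|\Delta^2h\|_2\big).
\]
Since $h$ is bounded in $H^1$, the Brezis--Gallouet inequality \cite{BG} gives $\|h\|_\infty^2\le C\log y$. Therefore
\[
y'\le C\big(1+\|h\|_{H^3}^2\big)\,y\log y .
\]
By \eqref{H3}, $\log\log y$ is bounded on $[0,T)$, contrary to Proposition \ref{prop:local}.
\end{proof}

\section{Rupture of Low Energy Solutions}\label{sec:energy}

Here we prove Theorem \ref{thm:energy}. We assume \eqref{crit} and write $Z=\int_\Omega h^{-3}$. Jensen's inequality gives $Z\ge|\Omega|\bar h^{-3}$. The positive constants $c,C$ may depend on $\Omega$, $\bar h$ and $E(h_0)$, but not on $t$.

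\begin{lemma}\label{lem:virial}
For $0<t<T$ we have $\int_\Omega(\bar h-h)p\ge cZ$.
\end{lemma}

\begin{proof}
By \eqref{crit}, $E(h_0)=-\frac{16}{81}|\Omega|b^{-2}$ for some $b\in(0,\bar h)$. The minimum of $bs^{-3}-2s^{-2}$ over $s>0$ is $-\frac{32}{27}b^{-2}$, attained at $s=3b/4$. Integrating by parts and using $E(h)\le E(h_0)$, we obtain
\[
\int_\Omega(\bar h-h)p=-2E(h)+\frac13\int_\Omega\big(bh^{-3}-2h^{-2}\big)+\frac{\bar h-b}3Z\ge\frac{\bar h-b}3Z .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:diss}
For $0<t<T$ we have $D\ge cZ^{23/27}$.
\end{lemma}

\begin{proof}
Let $G=\|h\|_{H^1}$. Since $E(h)<0$, we have $G^2\le C(1+\int h^{-2})\le CZ^{2/3}$. Since the volume is fixed, the Gagliardo--Nirenberg inequality gives $\|h\|_q\le C_qG^{1-1/q}$ for $1<q<\infty$.

For $f$ of mean zero, let $\mathcal Tf=\nabla\phi$, where $-\Delta\phi=f$ and $\partial_\nu\phi=0$. Then
\[
\int_\Omega fp=\int_\Omega\mathcal Tf\cdot\nabla p,\qquad\|\mathcal Tf\|_{W^{1,q}}\le C_q\|f\|_q .
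\]
Put $V=\mathcal T(\bar h-h)$ and $I=\int_\Omega|V|^2h^{-3}$. Lemma \ref{lem:virial} and the Cauchy--Schwarz inequality give
\begin{equation}\label{ID}
Z^2\le CID .
\end{equation}

The bound $I\le\|V\|_\infty^2Z$ is too weak for our purpose. Instead we test the pressure a second time, against $\psi=|V|^2-|\Omega|^{-1}\|V\|_2^2$. By the Sobolev inequality,
\[
\|V\|_2\le C\|h\|_{6/5}\le CG^{1/6},\qquad\|V\|_6\le C\|h\|_{3/2}\le CG^{1/3},
\]
and also $\|\nabla V\|_3\le CG^{2/3}$. Consequently
\[
\|\mathcal T\psi\|_\infty\le C\|\psi\|_3\le CG^{2/3},\qquad\|\nabla\psi\|_2\le2\|V\|_6\|\nabla V\|_3\le CG .
\]
Since $h^{-3}=3(p+\Delta h)$ and $\|\nabla p\|_1\le Z^{1/2}D^{1/2}$,
\begin{align*}
I&=|\Omega|^{-1}\|V\|_2^2\,Z+3\int_\Omega\mathcal T\psi\cdot\nabla p-3\int_\Omega\nabla\psi\cdot\nabla h\\
&\le C\big(G^{1/3}Z+G^{2/3}Z^{1/2}D^{1/2}+G^2\big)\le C\big(Z^{10/9}+Z^{13/18}D^{1/2}\big).
\end{align*}
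Inserting this in \eqref{ID}, we find $D\ge cZ^{8/9}$ or $D\ge cZ^{23/27}$. As $Z$ is bounded below, the latter holds in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
We have $0<-E(h)\le\frac16\int h^{-2}\le CZ^{2/3}$. By \eqref{energy} and Lemma \ref{lem:diss},
\[
\frac d{dt}(-E)\ge c\,(-E)^{23/18}.
\]
Hence $T<\infty$, and Lemma \ref{lem:cont} applies.
\end{proof}

\section{Self-similar Rupture Solutions}\label{sec:profile}

We now prove Theorem \ref{thm:profile}. In this section
\[
\theta=r\frac d{dr},\qquad\sigma=\frac25r^{5/2},\qquad\omega=\frac{\sqrt3}2 .
\]
If $H=r^{1/2}u$, then $P=r^{-3/2}\big(\frac13u^{-3}-(\theta+\frac12)^2u\big)$, and the second equation of \eqref{profile} is $\theta(H^3\theta P)=\sigma\theta u$. So for $r>0$, \eqref{profile} is equivalent to
\begin{equation}\label{ueq}
\theta\Big[u^3\big(\theta-\tfrac32\big)\big(\theta+\tfrac12\big)^2u+\frac{\theta u}u\Big]+\sigma\,\theta u=0 .
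\end{equation}
Every positive constant solves \eqref{ueq}, and $u=c_*$ corresponds to $P=0$.

The linearization of \eqref{profile} at $(H,P)=(c_*r^{1/2},0)$ is
\begin{equation}\label{lin}
\theta^2v+\frac34v=-r^2q,\qquad c_*^3\,(r^{5/2}q')'=\frac r5\,(2\theta v-v).
\end{equation}
We regard it as a fourth order equation for $v$, with $q$ determined by $v$. For $w=r^{-1/2}v$ it reads
\[
\big(\chi(\theta)+\sigma\big)\,\theta w=0,\qquad\chi(s)=c_*^3\big(s-\tfrac32\big)(s^2+s+1).
\]
Each root $s$ of $\chi$ gives a solution on $(0,\infty)$,
\begin{equation}\label{series}
w_s=r^s\sum_{j=0}^\infty\frac{s}{s+5j/2}\cdot\frac{(-\sigma)^j}{\prod_{n=1}^j\chi(s+5n/2)} .
\end{equation}
Let $v_1=r^{1/2}w_{-1/2+i\omega}$ and $v_2=r^{1/2}w_{3/2}$, with pressures $q_1,q_2$. As $r\to0$,
\begin{equation}\label{basis}
\begin{aligned}
v_1&=r^{i\omega}+O(r^{5/2}),&\qquad q_1&=O(r^{1/2}),\\
v_2&=r^2+O(r^{9/2}),& q_2&=-\tfrac{19}4+O(r^{5/2}).
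\end{aligned}
\end{equation}
Thus $\re v_1$, $\im v_1$, $v_2$ and $r^{1/2}$ form a basis of the real solutions of \eqref{lin}.

We begin with the solutions which behave correctly at infinity. Given $R>0$, we write $JH=(H,H',H'',H''')(R)$ and $J_*=J(c_*r^{1/2})$.

\begin{lemma}\label{lem:outer}
There exist $R>0$ and a $C^1$ map $\mathcal G$ from a neighborhood of $J_*$ in $\R^4$ to $\R^2$, with $\mathcal G(J_*)=0$, which has the following properties.

(i) If $H$ solves \eqref{profile} near $R$ and $\mathcal G(JH)=0$, then $H$ extends to a positive solution on $[R,\infty)$, and $|r^{-1/2}H-c_*|\le C|JH-J_*|$ there. For some $A>0$, $H-Ar^{1/2}$ and all its derivatives decay faster than any power of $r$.

(ii) The map $\ell(v)=\mathcal G'(J_*)Jv$, defined on the real solutions of \eqref{lin}, is onto $\R^2$. Moreover $\ell(r^{1/2})=0$ and $\ell(v_2)\ne0$.
\end{lemma}

\begin{proof}
Expanding \eqref{ueq} and dividing by $u^3$, we get
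\[
\theta^4u+\sigma u^{-3}\theta u=\sum_{j=1}^3\alpha_j(u,\theta u)\,\theta^ju,
\]
where the $\alpha_j$ are smooth for $u>0$. Let $\xi=\frac65\sigma^{1/3}$, so that $\theta=\sigma^{1/3}\,d/d\xi$, and let
\[
Y=\big(\theta u,\ \sigma^{-1/3}\theta^2u,\ \sigma^{-2/3}\theta^3u\big)^{\top}.
\]
The equation becomes
\begin{equation}\label{system}
\frac{du}{d\xi}=\frac{6Y_1}{5\xi},\qquad\frac{dY}{d\xi}=\Lambda Y+\mathcal B(\xi^{-1},u,Y_1)Y,\qquad
\Lambda=\begin{pmatrix}0&1&0\\0&0&1\\-c_*^{-3}&0&0\end{pmatrix},
\end{equation}
where $\mathcal B$ is a smooth matrix function near $[0,1]\times\{(c_*,0)\}$ and $\mathcal B(0,c_*,0)=0$. The eigenvalues of $\Lambda$ are $-1/c_*<-1/2$ and $e^{\pm i\pi/3}/c_*$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections onto the stable line and the unstable plane.

For $\xi_0\ge1$, let $\mathcal Y$ be the Banach space of continuous $Y:[\xi_0,\infty)\to\R^3$ with finite norm $\sup e^{(\xi-\xi_0)/2}|Y(\xi)|$. For $a\in\R$ and $b\in\Pi_-\R^3$ we set $u=a+\frac65\int_{\xi_0}^\xi Y_1\,d\zeta/\zeta$ and
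\[
\Gamma(a,b,Y)=e^{\Lambda(\xi-\xi_0)}b+\int_{\xi_0}^\xi e^{\Lambda(\xi-\zeta)}\Pi_-\mathcal BY\,d\zeta-\int_\xi^\infty e^{\Lambda(\xi-\zeta)}\Pi_+\mathcal BY\,d\zeta .
\]
Near $(c_*,0,0)$ this is a $C^1$ map into $\mathcal Y$. It satisfies $\Gamma(a,0,0)=0$ and $\|\partial_Y\Gamma(c_*,0,0)\|\le C/\xi_0$, with $C$ independent of $\xi_0$. Fix $\xi_0>2C$, and let $R$ be the corresponding value of $r$. The implicit function theorem gives a $C^1$ family of fixed points $Y^{a,b}\in\mathcal Y$ with $Y^{a,0}=0$. These solve \eqref{system} with $u(\xi_0)=a$ and $\Pi_-Y(\xi_0)=b$.

The values $(a,Y^0)=(u,Y)(\xi_0)$ are linear coordinates for $JH$. In these coordinates we define
\[
\mathcal G=\Pi_+Y^0-\Pi_+Y^{a,\Pi_-Y^0}(\xi_0)\in\Pi_+\R^3\cong\R^2 .
\]
If $\mathcal G=0$, the solution belongs to the family just constructed. Then $|u-c_*|\le C|JH-J_*|$, and $u$ has a limit $A$, which is positive if the neighborhood is small. Both $u-A$ and $Y$ are $O(e^{-\xi/2})$. Differentiating \eqref{system} gives the same bound for all their $\xi$-derivatives. This proves (i).

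Clearly $\mathcal G'(J_*)$ is onto. The kernel of $\ell$ consists of the derivatives of our family with respect to $(a,b)$ at $(c_*,0)$. So it contains $r^{1/2}$, and every element $r^{1/2}w$ of it satisfies $\theta w\to0$ as $r\to\infty$. On the other hand, by \eqref{series},
\[
\theta w_{3/2}=\frac32r^{3/2}\Psi(\sigma),\qquad\Psi(\sigma)=\sum_{j=0}^\infty\frac{(-\sigma)^j}{\prod_{n=1}^j\chi(3/2+5n/2)} .
\]
Since $\chi(3/2+5n/2)\ge n^3$, the function $\Psi$ is entire, nonconstant and of order at most $1/3$. By the Phragm\'en--Lindel\"of principle, an entire function of order less than $1/2$ which is bounded on a ray is constant. Hence $\Psi$ is unbounded on $(0,\infty)$, and $\ell(v_2)\neq0$.
\end{proof}

Near the origin our profiles will be close to rescalings of the smooth steady state $W$ of zero pressure,
\[
(rW')'=\frac r3W^{-3},\qquad W(0)=1,\quad W'(0)=0 .
\]
Its oscillation around the singular solution is a familiar feature of Emden--Fowler equations. We need the following form of it.

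\begin{lemma}\label{lem:W}
$W$ is defined on $[0,\infty)$ and $W^4\ge1+r^2/3$. There is $B\in\mathbb C\setminus\{0\}$ such that $\phi=W-c_*r^{1/2}$ satisfies
\[
\theta^j\big(\phi-\re(Br^{i\omega})\big)\to0\quad\text{as }r\to\infty,\qquad j=0,1 .
\]
In particular, $\phi$ and $2\theta W-W=2\theta\phi-\phi$ are bounded on $(0,\infty)$.
\end{lemma}

\begin{proof}
$W$ is increasing, so $\frac r6W^{-3}\le W'\le\frac r6$. This gives global existence and the lower bound. In the variable $s=\log r$, the function $u=r^{-1/2}W$ satisfies
\[
u_{ss}+u_s+\frac14u-\frac13u^{-3}=0 .
\]
The quantity $\frac12u_s^2+\frac18u^2+\frac16u^{-2}$ has derivative $-u_s^2$, so LaSalle's principle gives $(u,u_s)\to(c_*,0)$. The convergence is exponential, since the eigenvalues at this point are $-\frac12\pm i\omega$. Now
\[
\phi_{ss}+(\omega^2+\beta)\phi=0,\qquad\beta=\frac{c_*^{-3}-u^{-3}}{3(u-c_*)}-\frac34=O(|u-c_*|).
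\]
Hence $\zeta=(\phi-i\phi_s/\omega)e^{-i\omega s}$ satisfies $|\zeta_s|\le|\beta||\zeta|/\omega$. Since $\beta$ is integrable at $+\infty$ and $\phi\not\equiv0$, $\zeta$ has a nonzero limit $B$.
\end{proof}

For real $\vartheta$ and $m$, put $\eta=e^{-\vartheta/\sqrt3}$, and let $H^{\vartheta,m}$ be the solution of \eqref{profile} with
\[
H(0)=\eta,\qquad P(0)=\eta m,\qquad H'(0)=P'(0)=0 .
\]
Local existence, uniqueness and continuous dependence follow by contraction from the integrated form of \eqref{profile}. By elliptic regularity, $H(|y|)$ and $P(|y|)$ are smooth at the origin.

\begin{lemma}\label{lem:inner}
Let $R,m_0>0$. For large $\vartheta$ and $|m|\le m_0$, the solution $H^{\vartheta,m}$ exists and is positive on $[0,R]$, and $|H^{\vartheta,m}-c_*r^{1/2}|\le C\eta$ there. As $\vartheta\to\infty$,
\[
\frac{H^{\vartheta,m}-c_*r^{1/2}}\eta-\re\big(Be^{i\vartheta}v_1\big)+\frac4{19}mv_2\to0\quad\text{in }C^3_{\rm loc}((0,R]),
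\]
uniformly for $|m|\le m_0$.
\end{lemma}

\begin{proof}
Let $W_\eta(r)=\eta W(r/\eta^2)$. It solves the same equation as $W$, and $W_\eta^4\ge\eta^4+r^2/3$. Write $H=W_\eta+\eta z$ and $P=\eta q$. Consider any interval $[0,r_1]\subset[0,R]$ on which the solution exists and
\begin{equation}\label{boot}
H\ge(3/4)^{1/4}\,W_\eta .
\end{equation}
There $H^4\ge r^2/4$, and
\begin{gather}
\theta^2z+Vz=-r^2q,\qquad V=r^2\,\frac{W_\eta^{-3}-H^{-3}}{3(H-W_\eta)},\label{zeq}\\
rH^3q'=\frac15\int_0^rs\big[(2\theta W-W)(s/\eta^2)+(2\theta z-z)(s)\big]\,ds.\label{qeq}
\end{gather}
By the mean value theorem, $0\le V\le4$. So $n=(z^2+(\theta z)^2)^{1/2}$ satisfies, almost everywhere,
\[
\theta n\le\tfrac12|1-V|\,n+r^2|q|\le\tfrac32n+r^2|q| .
\]
Since $n=O(r^2)$ at the origin, integration gives $n(r)\le2r^2Q(r)$, where $Q(r)=\max_{[0,r]}|q|$. Then \eqref{qeq} and Lemma \ref{lem:W} give $|q'|\le Cr^{-1/2}(1+r^2Q)$. By Gronwall's inequality $Q\le C$, and therefore
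\begin{equation}\label{zq}
|z|+|\theta z|\le Cr^2,\qquad|q-m|+|\theta q|\le Cr^{1/2},
\end{equation}
where $C$ depends only on $R$ and $m_0$. In particular $|H-W_\eta|\le C\eta W_\eta$, so \eqref{boot} is strict when $\eta$ is small. By continuation, the solution exists and satisfies \eqref{boot} and \eqref{zq} on all of $[0,R]$.

It follows that $v=\eta^{-1}(H-c_*r^{1/2})=\phi(r/\eta^2)+z$ is bounded on $[0,R]$. It satisfies
\[
\theta^2v+r^2v\int_0^1\big(c_*r^{1/2}+\lambda\eta v\big)^{-4}d\lambda=-r^2q,\qquad(rH^3q')'=\frac r5(2\theta v-v).
\]
On compact subsets of $(0,R]$, the pair $(v,q)$ is bounded in $C^1$, and hence in $C^4$ by these equations. Take any sequence with $\vartheta\to\infty$ and $|m|\le m_0$. Along a subsequence, $e^{i\vartheta}\to e^{i\vartheta_\infty}$, $m\to m_\infty$, and $(v,q)$ converges in $C^3_{\rm loc}((0,R])$ to a solution $(v_\infty,q_\infty)$ of \eqref{lin}. Since $\eta^{-2i\omega}=e^{i\vartheta}$, Lemma \ref{lem:W} and \eqref{zq} give
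\[
v_\infty=\re\big(Be^{i\vartheta_\infty}r^{i\omega}\big)+O(r^2),\qquad q_\infty=m_\infty+O(r^{1/2}).
\]
We expand $v_\infty$ in our basis and compare with \eqref{basis}. The first relation determines the coefficients of $\re v_1$, $\im v_1$ and $r^{1/2}$, and the second determines that of $v_2$. The result is $v_\infty=\re(Be^{i\vartheta_\infty}v_1)-\frac4{19}m_\infty v_2$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Let $R$, $\mathcal G$ and $\ell$ be as in Lemma \ref{lem:outer}. Choose coordinates in $\R^2$ so that $-\frac4{19}\ell(v_2)=(0,1)$. The first component of $\ell$ vanishes on $v_2$ and on $r^{1/2}$. Since $\ell$ is onto, this component does not vanish on both $\re v_1$ and $\im v_1$. As $B\neq0$, we conclude that
\[
\ell\big(\re(Be^{i\vartheta}v_1)\big)=\big(\gamma\sin(\vartheta-\vartheta_0),\ b(\vartheta)\big)
\]
for some $\gamma\ne0$, $\vartheta_0\in\R$ and a bounded function $b$. Let $m_0=1+\sup|b|$. By Lemma \ref{lem:inner},
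\begin{equation}\label{match}
\eta^{-1}\mathcal G\big(JH^{\vartheta,m}\big)=\big(\gamma\sin(\vartheta-\vartheta_0),\ m+b(\vartheta)\big)+o(1)
\end{equation}
as $\vartheta\to\infty$, uniformly for $|m|\le m_0$.

For a large integer $k$, consider the rectangle $|\vartheta-\vartheta_0-k\pi|\le1$, $|m|\le m_0$. The left side of \eqref{match} is continuous there. Its first component has opposite signs on the two sides where $\vartheta$ is constant, and its second component has opposite signs on the other two. By the Poincar\'e--Miranda theorem it has a zero $(\vartheta_k,m_k)$.

By Lemma \ref{lem:outer}(i), $H_k=H^{\vartheta_k,m_k}$ is a rupture profile. From \eqref{match} we get $\vartheta_k-\vartheta_0-k\pi\to0$, which gives the limit of $H_{k+1}(0)/H_k(0)$. Finally, Lemmas \ref{lem:outer} and \ref{lem:inner} give
\[
|H_k-c_*r^{1/2}|\le CH_k(0)\,(1+r^{1/2})\quad\text{on }[0,\infty),
\]
and the other assertions follow.
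\end{proof}

\section{Rupture at Prescribed Points}\label{sec:domain}

It remains to prove Theorem \ref{thm:domain}. It is convenient to let the rupture occur at $t=0$. We write \eqref{tfe} as
\[
\mathcal F(h):=h_t+\nabla\cdot(h^3\nabla\Delta h)+\Delta\log h=0,
\]
and denote the linearization of $\mathcal F$ at $g$ by
\[
\mathcal P_gv=v_t+\nabla\cdot\big(g^3\nabla\Delta v+3g^2v\nabla\Delta g\big)+\Delta(v/g).
\]
Fix a rupture profile $H$. On $\mathbb H=\R^2\times(-\infty,0)$ let
\[
U=|t|^{1/5}H\big(|x|/|t|^{2/5}\big),\qquad\rho=\big(|x|^2+|t|^{4/5}\big)^{1/2}.
\]
The function $U$ is smooth and positive on $\overline{\mathbb H}\setminus\{0\}$, and $U(\lambda x,\lambda^{5/2}t)=\lambda^{1/2}U(x,t)$. Hence $U\ge c\rho^{1/2}$ and $|\nabla^kU|\le C_k\rho^{1/2-k}$.

We will solve $\mathcal P_Uv=f$ with $v$ much smaller than $U$ near the origin. No initial value is prescribed, so stability of $U$ is not needed. We start with an estimate for the formal adjoint.

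\begin{lemma}\label{lem:adjoint}
There exist $\kappa\in[\frac{13}2,\frac{15}2]$ and $C>0$ such that
\[
\int_{\mathbb H}|\phi|^2\rho^{\kappa-5}\le C\int_{\mathbb H}|\mathcal P_U^*\phi|^2\rho^\kappa\quad\text{for all }\phi\in C_c^\infty(\mathbb H).
\]
\end{lemma}

\begin{proof}
Let $y=x/|t|^{2/5}$, $s=-\log|t|$, $\mu=(2\kappa-1)/10$ and $\phi=e^{\mu s}\varphi(y,s)$. Then $|t|\,\mathcal P_U^*\phi=e^{\mu s}(L-\mu-\partial_s)\varphi$, where
\[
L=L_0-\tfrac25\,y\cdot\nabla,\qquad L_0\varphi=\Delta\nabla\cdot(H^3\nabla\varphi)-3H^2\nabla\Delta H\cdot\nabla\varphi+H^{-1}\Delta\varphi .
\]
Write $\jy=(1+|y|^2)^{1/2}$. In this proof, $(\cdot,\cdot)_\kappa$ and $\|\cdot\|_\kappa$ refer to the complex space $L^2_\kappa=L^2(\R^2,\jy^\kappa dy)$. We have $\rho^{-5}\le|t|^{-2}$ and
\[
|t|^{-2}\rho^\kappa\,dx\,dt=e^{-2\mu s}\jy^\kappa\,dy\,ds .
\]
By Plancherel's theorem in $s$, it suffices to find $\kappa$ such that
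\begin{equation}\label{resolvent}
\|\varphi\|_\kappa\le C\|(L-z)\varphi\|_\kappa\quad\text{for }\varphi\in C_c^\infty(\R^2),\ \re z=\mu .
\end{equation}

We first derive a G\aa rding inequality. The principal part of $L_0$ is $H^3\Delta^2$, and $H^3\ge c\jy^{3/2}$. The coefficients of the derivatives of order $j$ are $O(\jy^{j-5/2})$, and each differentiation of them gains a factor $\jy^{-1}$. Let $I_j=\int\jy^{\kappa-5/2+2j}|\nabla^j\varphi|^2$. Integration by parts and Young's inequality give
\[
\re(L_0\varphi,\varphi)_\kappa\ge cI_2-C(I_1+I_0),\qquad I_1\le C\big(I_0+I_0^{1/2}I_2^{1/2}\big).
\]
For the transport term,
\[
\re\big(-\tfrac25\,y\cdot\nabla\varphi,\varphi\big)_\kappa=\frac{\kappa+2}5\|\varphi\|_\kappa^2-\frac\kappa5\|\varphi\|_{\kappa-2}^2 .
\]
Therefore
\begin{equation}\label{garding}
\re(L\varphi,\varphi)_\kappa\ge cI_2+\frac{\kappa+2}5\|\varphi\|_\kappa^2-C\|\varphi\|_{\kappa-2}^2 .
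\end{equation}
This extends to the domain of the closure $\overline L_\kappa$ of $L|_{C_c^\infty}$ in $L^2_\kappa$. By Rellich's theorem, a sequence on which $\|\cdot\|_\kappa$ and $I_2$ are bounded is precompact in $L^2_{\kappa-2}$.

Next we claim that $\overline L_{13/2}$ has only finitely many eigenvalues with $\re z\le\frac75$. Otherwise take distinct such eigenvalues $z_n$, and apply the Gram--Schmidt process to corresponding eigenfunctions. We obtain an orthonormal sequence $e_n$ with $(Le_n,e_n)_{13/2}=z_n$. By \eqref{garding},
\[
cI_2(e_n)+\tfrac3{10}\le C\|e_n\|_{9/2}^2\le C .
\]
Since $e_n$ tends weakly to zero, compactness gives $\|e_n\|_{9/2}\to0$, a contradiction.

As $\kappa$ runs over $[\frac{13}2,\frac{15}2]$, $\mu$ runs over $[\frac65,\frac75]$. So we can choose $\kappa$ such that $\overline L_{13/2}$ has no eigenvalue of real part $\mu$. The same is then true of its restriction $\overline L_\kappa$.

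Suppose that \eqref{resolvent} fails. Then there are $\varphi_n\in C_c^\infty$ and $z_n$ with $\|\varphi_n\|_\kappa=1$, $\re z_n=\mu$ and $\|(L-z_n)\varphi_n\|_\kappa\to0$. Since $\frac{\kappa+2}5-\mu=\frac12$, \eqref{garding} gives
\[
cI_2(\varphi_n)+\tfrac12\le C\|\varphi_n\|_{\kappa-2}^2+o(1).
\]
Hence a subsequence converges, weakly in $L^2_\kappa$ and strongly in $L^2_{\kappa-2}$, to some $\varphi\ne0$. Then $z_n\varphi_n\to L\varphi$ in distributions, so $z_n$ has a finite limit $z$. The graph of $\overline L_\kappa$ is weakly closed, and thus $\overline L_\kappa\varphi=z\varphi$. This contradicts the choice of $\kappa$.
\end{proof}

Define $M\in[1,\frac32]$ by $\kappa=2M+\frac92$. Only finitely many values of $\kappa$ were excluded above, so one $M$ serves for any finite set of profiles. Let
\[
Q_r=B_r\times(-r^{5/2},0),\qquad K=Q_2\setminus\overline{Q}_{1/2},\qquad K'=Q_4\setminus\overline{Q}_{1/4}.
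\]
For $j\in\mathbb Z$ write $f^j(x,t)=f(2^{-j}x,2^{-5j/2}t)$. Let $X$ be the Banach space of functions on $\mathbb H$ with
\[
\|f\|_X^2=\sum_{j\in\mathbb Z}2^{2j(M-5/2)}\|f^j\|_{L^8(K)}^2<\infty .
\]
We also use the pointwise quantities $[v]_n=\sum_{k=0}^n\rho^{k-1/2}|\nabla^kv|$.

We will need the standard $L^q$ and Schauder theory of uniformly parabolic equations of fourth order \cite{So}. The space $W^{4,1}_8$ consists of functions with four space derivatives and one time derivative in $L^8$. Since $8>2+4$, such functions have H\"older continuous space derivatives up to order three.

\begin{lemma}\label{lem:inverse}
There is a linear operator $\mathcal R$ on $X$ such that $v=\mathcal Rf$ solves $\mathcal P_Uv=f$ in $\mathbb H$ and
\[
[v]_3\le C\rho^{M-1/2}\|f\|_X,\qquad\big\|\rho^{-2}[v]_4\big\|_X\le C\|f\|_X .
\]
\end{lemma}

\begin{proof}
By scaling and H\"older's inequality, $\int f^2\rho^{5-\kappa}\le C\|f\|_X^2$. By Lemma \ref{lem:adjoint}, $\mathcal P_U^*\phi\mapsto\int f\phi$ is a well defined bounded functional on a subspace of $L^2(\mathbb H,\rho^\kappa)$. We apply the Riesz theorem in the closure of this subspace. It gives a distributional solution $v$, depending linearly on $f$, with
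\[
\sum_j2^{2jM}\|v^j\|_{L^2(K')}^2\le C\int_{\mathbb H}v^2\rho^{-\kappa}\le C\|f\|_X^2 .
\]
By the homogeneity of $U$, we have $\mathcal P_Uv^j=2^{-5j/2}f^j$. On $\overline{K'}$ the operator $\mathcal P_U$ is uniformly parabolic with smooth coefficients. Interior regularity, which holds up to the final time, gives
\[
\|v^j\|_{W^{4,1}_8(K)}\le C\big(2^{-5j/2}\|f^j\|_{L^8(K')}+\|v^j\|_{L^2(K')}\big).
\]
Hence $\sum_j2^{2jM}\|v^j\|^2_{W^{4,1}_8(K)}\le C\|f\|_X^2$. Both estimates follow by scaling back, the first by means of the embedding just mentioned.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Running the Neumann heat flow for a short time, we may assume that $h_*$ is smooth and positive on $\overline\Omega$ and satisfies \eqref{bc}. Let $U_i$, $\rho_i$, $X_i$ and $\mathcal R_i$ be the objects above for the profile $H^{(i)}$, centered at $a_i$. From now on $\rho=\min_i\rho_i$, also in the definition of $[v]_n$.

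\textit{An approximate solution.} Fix a small $\delta>0$. For $b\in[1-\delta,1+\delta]$ let
\[
g=\sum_i\chi_iU_i+\Big(1-\sum_i\chi_i\Big)bh_* .
\]
Here the $\chi_i\in C_c^\infty(\Omega;[0,1])$ have disjoint supports, and $\chi_i=1$ on $B_{3d}(a_i)$ for some $d>0$. Points in the plane have zero capacity, so the $\chi_i$ can be taken arbitrarily small in $H^1$. Since $U_i(\cdot,0)\in H^1(\Omega)\cap L^\infty(\Omega)$, we can thus arrange that
\begin{equation}\label{close}
\|g(\cdot,0)-bh_*\|_{H^1}\le\delta^2 .
\end{equation}
Below $0<\tau\le1$, and constants may depend on these choices but not on $\tau$ or $b$. On $\Omega\times(-1,0)$ we have $g\ge c\rho^{1/2}$ and $[g]_4\le C$. The error $\mathcal F(g)$ is bounded, and it vanishes for $x\in\bigcup_iB_{3d}(a_i)$.

For $f$ defined on $\Omega\times(-\tau,0)$, let $f_i$ be its restriction to $B_{2d}(a_i)\times(-\tau,0)$, and let $f_0=f-\sum_{i\ge1}f_i$. We extend all of these by zero. Let $\mathcal X_\tau$ be the Banach space with norm
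\[
\|f\|=\|f_0\|_{L^8}+\sum_{i\ge1}\|f_i\|_{X_i}.
\]
If $f$ vanishes for $x\in\bigcup_iB_d(a_i)$, then
\begin{equation}\label{short}
\|f\|\le C\|f\|_{L^8}\le C\tau^{1/8}\|f\|_{L^\infty}.
\end{equation}
In particular $\|\mathcal F(g)\|\le C_0\tau^{1/8}$.

\textit{An approximate inverse.} Modify $g$ by a fixed cutoff inside the balls $B_d(a_i)$ to obtain a smooth positive function $\tilde g$ on $\overline\Omega\times[-1,0]$. Let $w=\mathcal R_0f_0$ be the solution of
\[
w_t+\tilde g^3\Delta^2w=f_0\ \text{ in }\Omega\times(-1,0),\qquad\partial_\nu w=\partial_\nu\Delta w=0,\qquad w(\cdot,-1)=0 .
\]
By \cite{So}, $\|w\|_{W^{4,1}_8}\le C\|f_0\|_{L^8}$. For $i\ge1$ choose $\zeta_i\in C_c^\infty(B_{3d}(a_i))$ equal to $1$ on $B_{2d}(a_i)$. Choose a smooth $\zeta_0$ equal to $0$ on $\bigcup_iB_d(a_i)$ and to $1$ outside $\bigcup_iB_{2d}(a_i)$. Put
\[
\mathcal Sf=\sum_{i=0}^l\zeta_i\mathcal R_if_i .
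\]
Then $\partial_\nu\mathcal Sf=\partial_\nu\Delta\mathcal Sf=0$ on $\partial\Omega$, and Lemma \ref{lem:inverse} gives
\begin{equation}\label{Sbounds}
[\mathcal Sf]_3\le C\rho^{M-1/2}\|f\|\le C\|f\|,\qquad\big\|\rho^{-2}[\mathcal Sf]_4\big\|\le C\|f\| .
\end{equation}
We have $\zeta_if_i=f_i$ for all $i$. Also $g=U_i$ on the support of $\zeta_i$ for $i\ge1$, and $g=\tilde g$ on the support of $\zeta_0$. Hence
\[
\mathcal P_g\mathcal Sf=f+\mathcal Ef,
\]
where $\mathcal Ef$ vanishes for $x\in\bigcup_iB_d(a_i)$. Elsewhere it involves only space derivatives of the $\mathcal R_if_i$ of order at most three, with bounded coefficients. Thus $|\mathcal Ef|\le C\|f\|$, and \eqref{short} gives $\|\mathcal Ef\|\le C\tau^{1/8}\|f\|$.

\textit{The nonlinear problem.} Let $\mathcal N(v)=\mathcal F(g+v)-\mathcal F(g)-\mathcal P_gv$. For $h>0$, the expression $\rho^2(\mathcal F(h)-h_t)$ is a fixed smooth function of the quantities $\rho^{k-1/2}\nabla^kh$, $0\le k\le4$, and it is affine in those with $k=4$. So when $[v]_3$ and $[\tilde v]_3$ are small,
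\[
|\mathcal N(v)-\mathcal N(\tilde v)|\le C\rho^{-2}\Big(\big([v]_3+[\tilde v]_3\big)[v-\tilde v]_4+\big([v]_4+[\tilde v]_4\big)[v-\tilde v]_3\Big).
\]
By \eqref{Sbounds}, for small $f,\tilde f\in\mathcal X_\tau$,
\[
\|\mathcal N(\mathcal Sf)-\mathcal N(\mathcal S\tilde f)\|\le C\big(\|f\|+\|\tilde f\|\big)\|f-\tilde f\| .
\]
Consequently, for small $\tau$, the map
\[
f\mapsto-\mathcal F(g)-\mathcal Ef-\mathcal N(\mathcal Sf)
\]
is a contraction of the ball $\|f\|\le2C_0\tau^{1/8}$, uniformly in $b$.

Let $f$ be its fixed point and $h=g+\mathcal Sf$. For small $\tau$ we have $h\ge g/2$, and $h$ satisfies $\mathcal F(h)=0$ and \eqref{bc}. Away from the points $(a_i,0)$, $h$ is locally in $W^{4,1}_8$. By Schauder theory it is therefore smooth on $\overline\Omega\times(-\tau,0]$ except at these points. Since $M\ge1$, \eqref{Sbounds} gives
\begin{equation}\label{final}
|h-g|\le C\tau^{1/8}\rho,\qquad|\nabla(h-g)|\le C\tau^{1/8}.
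\end{equation}
The first of these is the asserted expansion near $(a_i,0)$.

\textit{The initial value.} Since $|\nabla U_i|\le C|x-a_i|^{-1/2}$, dominated convergence shows that $g(\cdot,t)\to g(\cdot,0)$ in $H^1$ as $t\to0$. By \eqref{close} and \eqref{final}, we can fix $\tau<\varepsilon$ so that
\[
\|h(\cdot,-\tau/2)-bh_*\|_{H^1}\le2\delta^2\quad\text{for all }b\in[1-\delta,1+\delta].
\]
If $\delta$ was chosen small enough, then $\|h(\cdot,-\tau/2)-h_*\|_{H^1}<\varepsilon$, and $\int_\Omega(h(\cdot,-\tau/2)-h_*)$ has opposite signs at $b=1\pm\delta$. The parameter $b$ enters the construction only away from the points $a_i$, and it does so continuously. Hence the fixed point and this integral are continuous in $b$, and the integral vanishes for some $b$. We restrict the corresponding solution to $[-\tau/2,0]$ and translate time by $T=\tau/2$.
\end{proof}

\end{document}
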